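\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{bm,amsfonts,amsthm,amsmath,amssymb,mathrsfs}

\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varpi}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\MD}{\mathscr{D}}
\newcommand{\ML}{\mathscr{L}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
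\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Rigorous slow-manifold limit of reaction--diffusion systems with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study reaction--diffusion systems on the circle, driven by multiplicative space-time white noise, in which a reaction term of size $\ve^{-2}$ pushes the solution towards a compact, normally attracting manifold of equilibria. No gradient structure is assumed. We show that the noise generates two divergent drifts along the manifold, of sizes $\ve^{-1}$ and $|\log\ve|$, and we compute both. Once they are subtracted, the solution converges in probability, at a polynomial rate and from unprepared data, to a geometric stochastic heat equation with values in the manifold. If they are not subtracted, the solution follows the leading one on a shorter time scale. This extends the theorem of Katzenberger and Funaki--Nagai from diffusions to stochastic heat equations.
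\end{abstract}

\tableofcontents

\section{Introduction}

Many stochastic models contain a fast mechanism whose stable states form a manifold. Examples are reversible chemical reactions, populations regulated through their total size, and ordered media with a broken continuous symmetry. For diffusions in $\R^d$ the outcome is classical. Katzenberger \cite{Kat} and Funaki and Nagai \cite{FN} proved that the process converges to a diffusion on the manifold, with a finite additional drift created by the noise. We refer to \cite{PR,EM} for explicit formulas and applications.

For spatially extended systems there are two versions of the question. If the Laplacian belongs to the fast dynamics, the slow manifold is typically a finite-dimensional family of profiles, such as kinks \cite{Fun95,FKV}. We are concerned with the other version, where only the reaction is fast and the limit should be a field with values in the manifold. Without noise, this is the passage from the Ginzburg--Landau equation to the harmonic map flow \cite{RSK,CS}.

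With noise, the expected limit has been constructed in its own right. Funaki \cite{Fun92} introduced the manifold-valued heat equation for noise that is regular in space. For space-time white noise the equation is singular. It was solved by Bruned, Gabriel, Hairer and Zambotti \cite{BGHZ}, following \cite{Hai16}, and a related process was obtained from Dirichlet forms in \cite{RWZZ}. These works start from the constrained equation. We know of no published result that derives it from an unconstrained equation with white noise, even for the passage from the linear to the nonlinear $O(d)$ sigma model.

The purpose of this paper is to carry out this derivation for an arbitrary smooth reaction term with a compact, normally attracting manifold of equilibria, and for arbitrary smooth noise coefficients. The direct analogue of the finite-dimensional theorem turns out to be false in general. We identify the two vector fields that obstruct it and prove that there is no other obstruction.

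The finite-dimensional proof applies It\^o's formula to the limit map of the fast flow. Here that formula produces the square of $\partial_xu$. The transverse part of $\partial_xu$ is as rough as the tangential part, so it cannot be discarded, although the distance to the manifold tends to zero. Moreover, the transverse relaxation rates depend on the solution, so the stiff term cannot be moved into a fixed linear operator. We remove it altogether by the nonlinear variation of constants formula of Alekseev \cite{Ale}. This gives an equation of generalised KPZ type with memory. We treat it in a regularity structure with a growing number of kernels, all but one of which tend to zero. Families of kernels were used for quasilinear equations in \cite{GH}, in a different way.

We first fix the notation and describe the two equations, and then give the results.

\subsection{Preliminaries}

Let $\T=\R/\mathbb Z$ and $\Delta=\partial_x^2$. We write $z=(t,x)$ and $|z|=|t|^{1/2}+|x|$, and we count degrees and space-time H\"older exponents parabolically. The heat kernel on $\R$, extended by zero to $t\le0$, is denoted by $G$.

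Let $\xi_1,\dots,\xi_m$ be independent space-time white noises on $\R\times\T$. Repeated noise indices are summed. We fix a smooth, compactly supported mollifier which has integral one, is even in $x$ and vanishes for $t\le0$. The mollification of $\xi_i$ at parabolic scale $\vr$ is $\xi_{i,\vr}$. The notation $O_\PP(a_\ve)$ stands for $a_\ve$ times a tight family of random variables.

\subsection{The stiff system}

Let $X,B,\sigma_1,\dots,\sigma_m$ be smooth vector fields on $\R^d$. Consider the It\^o equation
\begin{align}\label{raw}
\partial_tu=\Delta u+\ve^{-2}X(u)+B(u)+\sigma_i(u)\xi_i .
\end{align}

\begin{assumption}\label{ass}
The field $X$ vanishes on a compact submanifold $M\subset\R^d$ without boundary. For every $p\in M$, the matrix $A(p)=-DX(p)$ has $d-\dim M$ eigenvalues with positive real part, counted with multiplicity.
\end{assumption}

This assumption is in force throughout. Let $\varphi_s$ be the flow of $X$, let $\mathcal O$ be the basin of attraction of $M$, and let
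\begin{align*}
\vp=\lim_{s\to\infty}\varphi_s:\mathcal O\to M.
\end{align*}
This map is smooth (see \cite{Fal} and Lemma \ref{flow}). On $M$ we have $D\varphi_s=e^{-sA}$. Hence $P=D\vp$ is the projection onto $TM=\ker A$ along the range of $A$. It need not be orthogonal. It defines a torsion-free connection on $M$,
\begin{align}\label{conn}
\nabla_vY=P\,DYv=DYv-D^2\vp[v,Y].
\end{align}
The second equality follows by differentiating $PY=Y$ along $M$.

On $M$ we also define
\begin{align*}
Q=\sigma_i\otimes\sigma_i,\qquad \ML=A\otimes1+1\otimes A,\qquad
\ML^{1/2}=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-s\ML})s^{-3/2}\ud s .
\end{align*}
In this notation, the noise-induced drift of \cite{Kat,FN} is $\frac12D^2\vp[Q]$.

\subsection{The geometric stochastic heat equation}

Let $\nabla_vY=DYv+\Gamma[v,Y]$ be any torsion-free connection on a Euclidean space, and let $b,\bar\sigma_i$ be smooth vector fields. With $R(Y,Z)=[\nabla_Y,\nabla_Z]-\nabla_{[Y,Z]}$, set
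\begin{align}\label{H}
H(\nabla,\bar\sigma)=\frac1{4\sqrt3\,\pi}\,R\big(\bar\sigma_i,\nabla_{\bar\sigma_k}\bar\sigma_i-2\nabla_{\bar\sigma_i}\bar\sigma_k\big)\bar\sigma_k .
\end{align}
The main theorem of \cite{BGHZ} provides a counterterm
\begin{align}\label{geo-ct}
\Fc_\vr(\Gamma,\bar\sigma)=-\frac{\bar c}{\vr}\nabla_{\bar\sigma_i}\bar\sigma_i-|\log\vr|\,H(\nabla,\bar\sigma)+\Fc(\Gamma,\bar\sigma)
\end{align}
with the following properties. The field $\Fc$ is a linear combination of iterated covariant derivatives of the $\bar\sigma_i$, with indices summed in pairs. Its coefficients, and the constant $\bar c$, do not depend on $\Gamma$, $\bar\sigma$ or the dimension. For H\"older initial data, the solutions of
\begin{align}\label{gshe-moll}
\partial_tw_\vr=\Delta w_\vr+\Gamma(w_\vr)[\partial_xw_\vr,\partial_xw_\vr]+(b+\Fc_\vr)(w_\vr)+\bar\sigma_i(w_\vr)\xi_{i,\vr}
\end{align}
converge in probability, in H\"older norms, to a process $w$, up to its explosion time $T_*$. If $\Gamma=0$, then $w$ is the It\^o solution (see also \cite{HP}). There is a one-parameter family of such solution theories, and we fix one of them. The sign convention in \eqref{H} is checked in Appendix \ref{appH}.

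By \eqref{conn}, the manifold $M$ is totally geodesic for $\Gamma=-D^2\vp$. If $b$ and the $\bar\sigma_i$ are tangent to $M$, then so is $\Fc_\vr$. A solution starting in $M$ then stays in $M$ and depends only on the data along $M$. We call it the solution of
\begin{align}\label{gshe}
\partial_tw=\nabla_{\partial_xw}\partial_xw+b(w)+\bar\sigma_i(w)\xi_i .
\end{align}

\subsection{Main results}

With the connection \eqref{conn}, define two vector fields on $M$ by
\begin{align}\label{Y}
Y_1=\frac1{4\sqrt2}\,D^2\vp\big[\ML^{1/2}Q\big],\qquad Y_2=H(\nabla,P\sigma).
\end{align}
Both are tangent to $M$. For $Y_1$, take a function $f$ vanishing on $M$. Differentiating $f\circ\vp=0$ twice gives $Df\,D^2\vp=-D^2f\circ(P\otimes P)$, and $(P\otimes P)\ML^{1/2}=0$. We fix smooth extensions of $Y_1,Y_2$ to $\R^d$, and consider the corrected system
\begin{align}\label{main}
\partial_tu^\ve=\Delta u^\ve+\ve^{-2}X(u^\ve)+B_\ve(u^\ve)+\sigma_i(u^\ve)\xi_i,\qquad
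B_\ve=B-\ve^{-1}Y_1-|\log\ve|\,Y_2 .
\end{align}

\begin{theorem}\label{thm1}
There is a smooth tangent vector field $V$ on $M$, depending only on $X$, $\sigma$ and the extension of $Y_1$, with the following property. Let $u_0\in C^\alpha(\T;\mathcal O)$ for some $\alpha>0$, and let $u^\ve$ solve \eqref{main} with initial value $u_0$. Let $w$ be the $M$-valued solution of
\begin{align}\label{limit}
\partial_tw=\nabla_{\partial_xw}\partial_xw+(PB+V)(w)+(P\sigma_i)(w)\xi_i,\qquad w(0)=\vp(u_0),
\end{align}
with explosion time $T_*$. Then there is $\delta>0$ such that, for every $T>0$,
\begin{align*}
\lim_{\ve\to0}\PP\Big(T<T_*,\ \sup_{t\le T}\big\|u^\ve(t)-w(t)-\big(\varphi_{t/\ve^2}(u_0)-\vp(u_0)\big)\big\|_{L^\infty}>\ve^\delta\Big)=0 .
\end{align*}
The supremum is understood to be infinite if $u^\ve$ explodes before time $T$.
\end{theorem}

The field $V$ is given by \eqref{V} in terms of finite renormalisation constants. We do not evaluate these constants, and we do not optimise $\delta$. The second result shows that neither correction can be omitted.

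\begin{theorem}\label{thm2}
Let $u$ solve the uncorrected system \eqref{raw} with $u_0\in C^\alpha(\T;\mathcal O)$. Take either $k=1$ and $\mu=\ve$, or, if $Y_1$ vanishes on $M$, $k=2$ and $\mu=|\log\ve|^{-1}$. Let $\psi_t$ be the flow of $Y_k$ on $M$. Then, for $0<t_0<t_1$,
\begin{align*}
\sup_{t_0\le t\le t_1}\big\|u(\mu t)-\psi_t(\vp(u_0))\big\|_{L^\infty}\to0\quad\text{in probability as }\ve\to0.
\end{align*}
\end{theorem}

Thus the solutions of \eqref{raw} converge uniformly near $t=0$, for all $M$-valued H\"older data, if and only if $Y_1=Y_2=0$. Appendix \ref{appEx} shows that both divergences occur. For Langevin dynamics the statement simplifies.

\begin{corollary}\label{cor}
Let $X=-\operatorname{grad}F$ and $\sigma_i=\sqrt{2\theta}\,\mathbf e_i$, where $\mathbf e_1,\dots,\mathbf e_d$ is the standard basis. Then $\nabla$ is the Levi-Civita connection of $M$, and
\begin{align*}
Y_1=-\frac\theta2\operatorname{grad}_M\tr\,(D^2F)^{1/2},\qquad Y_2=0.
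\end{align*}
Suppose in addition that $F$ and $M$ are invariant under a group of isometries of $\R^d$ which preserves no nonzero tangent vector field on $M$. Then Theorem \ref{thm1} holds for \eqref{raw} itself, with $V=0$.
\end{corollary}

The function $\frac12\tr(D^2F)^{1/2}$ is the zero-point energy of the transverse modes, familiar from constrained quantum mechanics \cite{FH}. The last statement covers the $O(d)$ model and the uniaxial phase of the Landau--de Gennes potential. It also covers the biaxial minimisers of the two-tensor energy of Li and Xu \cite{LX}, under the nondegeneracy hypothesis made there.

Let us describe the proof. For any family of maps $\Phi_s$ with $\Phi_0=\id$, the mollified solution satisfies an exact integral identity, namely \eqref{duh}. We choose $\Phi$ by a Hilbert expansion,
\begin{align*}
\Phi=\varphi+\ve\chi^{(1)}+\ve^2|\log\ve|\,\chi^{(2)}.
\end{align*}
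The leading term cancels $\ve^{-2}X$. Two tasks remain.
\begin{itemize}
\item The counterterms produced by the identity must be expanded in $\ve$, up to an error that tends to zero.
\item The identity must be solved with bounds that are uniform in $\ve$.
\end{itemize}
Section \ref{tools} collects the tools. The first task is done in Section \ref{asym} by a scaling argument, which avoids evaluating new diagrams with four noises. The divergent terms can be absorbed by $\chi^{(1)}$ and $\chi^{(2)}$ under one solvability condition each, and these two conditions are \eqref{Y}. The second task, and the proof of Theorem \ref{thm1}, occupy Section \ref{rig}. Theorem \ref{thm2} and Corollary \ref{cor} are proved in Section \ref{further}.

\section{Fast flow, kernels and renormalisation}\label{tools}

\subsection{The fast flow}

Let $N$ be a compact neighbourhood of $M$ with smooth boundary. We denote by $\CF$ the Fr\'echet space of smooth families $(\Phi_s)_{s\ge0}$ of maps $N\to\R^d$ which have a limit $\Phi_\infty$, in the sense that all derivatives of $\Phi_s(u)-\Phi_\infty(u)$ decay faster than any power of $s$.

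\begin{lemma}\label{flow}
One can choose $N$ positively invariant and $c>0$ such that the following hold. We have $|X|\ge c\dist(\cdot,M)$ on $N$. For every smooth $f$ vanishing on $M$ and every $k$,
\begin{align*}
\|f\circ\varphi_s\|_{C^k(N)}+\|\varphi_s-\vp\|_{C^k(N)}\le Ce^{-cs}.
\end{align*}
Moreover, $\varphi\in\CF$.
\end{lemma}

\begin{proof}
Let $\nu(u)$ be the difference between $u$ and the nearest point of $M$. Every smooth $f$ vanishing on $M$ is, near $M$, a smooth matrix function times $\nu$. In particular $D\nu\,X=-E\nu$. For $p\in M$, the matrix $E(p)$ acts on the normal space as the map induced by $A(p)$ on $\R^d/T_pM$. We may take it to be the identity on $T_pM$. So its eigenvalues have positive real part near $M$, which gives the lower bound on $|X|$.

Let $\Sigma(u)$ be the positive definite solution of $\Sigma E+E^T\Sigma=1$. Put $|y|_s^2=y\cdot\Sigma(\varphi_s)y$. As long as $\varphi_s$ is close to $M$, the derivative of $\Sigma(\varphi_s)$ is small. Hence $y'=-E(\varphi_s)y+r$ implies $\frac{\ud}{\ud s}|y|_s\le-2c|y|_s+C|r|$. We take for $N$ a small sublevel set of $\nu\cdot\Sigma\nu$. It is positively invariant, and $y_s=\nu\circ\varphi_s=O(e^{-2cs})$.

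Suppose that $D^l\varphi_s$ is bounded and $D^ly_s=O(e^{-cs})$ for $l<k$. Set $a=|D^k\varphi_s|$ and $b=|D^ky_s|_s$. Differentiating the equations for $\varphi_s$ and $y_s$ gives
\begin{align*}
a'\le Cb+Ce^{-cs}(1+a),\qquad b'\le-2cb+Ce^{-cs}(1+a).
\end{align*}
By Gronwall's lemma $a+Cb/(2c)$ is bounded, and then $b=O(e^{-cs})$. By induction we obtain the estimate for $f\circ\varphi_s$. The other claims follow, because every $\partial_s^l\varphi_s$ with $l\ge1$ is of this form.
\end{proof}

\begin{lemma}\label{corrector}
Let $f\in\CF$, and suppose that $f_\infty=0$ on $M$. Then the problem
\begin{align*}
\partial_s\chi_s-D\chi_sX=f_s,\qquad\chi_0=0,
\end{align*}
has a solution in $\CF$.
\end{lemma}

\begin{proof}
The solution is $\chi_s=\int_0^sf_r\circ\varphi_{s-r}\ud r$. By Lemma \ref{flow}, in every $C^k(N)$ and for every $l$,
\begin{align*}
f_r\circ\varphi_{s-r}=f_\infty\circ\varphi_{s-r}+(f_r-f_\infty)\circ\vp+O\big((1+r)^{-l}e^{-c(s-r)}\big).
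\end{align*}
The first term is $O(e^{-c(s-r)})$. So the integral of each term converges as $s\to\infty$, faster than any power. By the equation, the same holds for the $s$-derivatives of $\chi$. Their limits vanish because $\chi$ is bounded.
\end{proof}

We next separate the variables $s$ and $u$. Let $e_0=1$, and let $e_1,e_2,\dots$ be the Hermite functions, with $e_1$ the Gaussian. Their Schwartz seminorms grow polynomially in the index. Let $\CS$ be the space of rapidly decreasing sequences $(\Phi^j)_{j\ge0}$ in $C^\infty(N;\R^d)$. Such a sequence defines an element of $\CF$,
\begin{align*}
\Phi_s=\sum_{j\ge0}e_j(s)\Phi^j,\qquad\Phi_\infty=\Phi^0.
\end{align*}
Conversely, extend $\Phi_s-\Phi_\infty$ to $s<0$ by Seeley's operator \cite{See}, and take Hermite coefficients. This gives a continuous linear right inverse $\CF\to\CS$ which acts only on the variable $s$. We use it to regard families as sequences. In particular, $\varphi^0=\vp$, and $\varphi^j=0$ on $M$ for $j\ge1$. When needed, functions on $N$ are extended to compactly supported functions on $\R^d$ by a fixed continuous linear operator.

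\subsection{The kernels}

The exponents used below are
\begin{align*}
0<\eta\le\tfrac1{16},\qquad\kappa=\eta/100,\qquad\gamma=\tfrac85 .
\end{align*}
The value of $\eta$ will be fixed in Subsection \ref{proof1}. Fix a large integer $r$ and a small $r_0>0$. By a \emph{kernel} we mean a function which is smooth away from $0$, even in $x$, supported in $\{t\ge0,|z|\le r_0\}$, and annihilates polynomials of degree at most $r$. We set
\begin{align*}
\|K\|_\beta=\max_{|k|\le r}\sup_z|z|^{3-\beta+|k|}|D^kK(z)|.
\end{align*}

Let $\zeta$ be a cutoff which is even in $x$, equals $1$ near $0$ and is supported in $\{|z|<r_0\}$. Choose smooth functions $\zeta_k$, supported in $\{t>0,|z|<r_0\}$ and even in $x$, which are dual to the monomials $z^k$ of degree at most $r$ that are even in $x$. Put $[K]=K-\sum_k(\int z^kK)\zeta_k$, and define
\begin{align*}
G_j^\ve=e_j(t/\ve^2)G,\qquad K_j^\ve=[\zeta G^\ve_j],\qquad
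K_j^{\ve,L}(t,x)=L^{-1}K_j^{\ve/L}(t/L^2,x/L).
\end{align*}
Thus $K_j^{\ve,L}$ is $G_j^\ve$ truncated at scale $L$. The kernel $K_0=K_0^\ve$ is the usual truncated heat kernel.

\begin{lemma}\label{kernels}
There is $n_0$ such that, for $j\ge1$, $\ve\le1$ and $\frac12\le L\le1$,
\begin{align*}
\|K_j^{\ve,L}\|_{2-\kappa}+\|K_j^{\ve,L}-K_j^\ve\|_{4-\kappa}\le C\ve^\kappa j^{n_0},\qquad
\|K_j^1-e_j(0)K_0\|_{4-\kappa}\le Cj^{n_0}.
\end{align*}
The periodisation of $G_j^\ve-K_j^\ve$ is smooth, with $C^r$ norm at most $C\ve^\kappa j^{n_0}$ on $\{t\le1\}$. For $j=0$ the same quantities are bounded by $C$.
\end{lemma}

\begin{proof}
For every $l$, the derivative $D^kG$ is $O\big(|z|^{-1-|k|}(\sqrt t/|z|)^l\big)$. Since $e_j$ is a Schwartz function, for $|k|\le r$ we get
\begin{align*}
|D^kG_j^\ve(z)|\le Cj^{n_0}|z|^{-1-|k|}(1+|z|/\ve)^{-3}.
\end{align*}
In particular, the moments of $\zeta G_j^\ve$ are $O(\ve^2j^{n_0})$. The differences $K_j^{\ve,L}-K_j^\ve$ and $G_j^\ve-K_j^\ve$ vanish in a fixed neighbourhood of $0$. This gives the bounds containing $\ve^\kappa$. The remaining bound holds because $e_j(t)-e_j(0)$ is $t$ times a smooth function.
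\end{proof}

\subsection{Trees and counterterms}

We use the regularity structures of \cite{Hai14,BHZ}. The symbols $\Xi_i$ have degree $-\frac32-\kappa$. For each label $j$ there are edges $\CI_j$ and $\CI_j'$, of degrees $2-\kappa$ and $1-\kappa$, which represent a kernel $K_j$ and $\partial_xK_j$. A node may have any number of outgoing edges $\CI_j$, together with either one noise or at most two edges $\CI'_j$. Apart from the labels, this is the structure of \cite{BGHZ}. We write $\CR$ for the reconstruction operator and $\CD^{\gamma,\eta}$ for the modelled distributions with a singularity at $t=0$.

At $\kappa=0$, a tree with $k$ noises has degree
\begin{align}\label{deg}
k/2-2+\operatorname{def}(\tau).
\end{align}
Here $\operatorname{def}(\tau)\ge0$ is the degree of the polynomial decorations plus the number of edges $\CI'$ that are missing at the nodes without noise. Let $g(\tau)$ be the BPHZ constants for $\xi_\vr$. They are determined by requiring that the renormalised stationary lift of every tree of negative degree has mean zero at the origin. The symmetries $\xi\mapsto-\xi$ and $x\mapsto-x$ show that $g(\tau)=0$ unless $k$ and $\operatorname{def}(\tau)$ are both even. Hence $g$ is supported on $\CT_2\cup\CT_4$, where $\CT_k$ is the set of trees with $k$ noises and $\operatorname{def}(\tau)=0$. These trees have at most six labelled edges. We compute $g$ with white noise on $\R^2$. For kernels supported in $\{|z|\le r_0\}$ and small $\vr$, this agrees with the periodic computation.

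For a smooth map $f$, set
\begin{align*}
\CN_f(u)=Df(u)\sigma_i(u)\xi_{i,\vr}-D^2f(u)[\partial_xu,\partial_xu].
\end{align*}
Let $\widehat\CN_f(U)$ be the same expression for a modelled distribution, with $\Xi_i$ in place of $\xi_{i,\vr}$. Given $\Phi\in\CS$, define recursively, with $v_a=\Upsilon_{\Phi^{j_a}}[\tau_a]$,
\begin{align*}
\Upsilon_f\Big[\Xi_i\prod_{a=1}^l\CI_{j_a}\tau_a\Big]&=D^l(Df\sigma_i)[v_1,\dots,v_l],\\
\Upsilon_f\Big[\CI'_{j_1}\tau_1\,\CI'_{j_2}\tau_2\prod_{a=3}^l\CI_{j_a}\tau_a\Big]&=-2D^lf[v_1,\dots,v_l].
\end{align*}
With $S(\tau)$ the symmetry factor, put
\begin{align}\label{C}
\CC[g;\Phi]f=\sum_{\tau\in\CT_2\cup\CT_4}\frac{g(\tau)}{S(\tau)}\Upsilon_f[\tau].
\end{align}
This is a linear differential operator in $f$. Each term is linear in the kernel and in the map $\Phi^j$ attached to each edge. In particular, \eqref{C} does not change if $K_j$ is divided and $\Phi^j$ is multiplied by the same constant.

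Besides the analytic estimates of \cite{Hai14}, we use the following three known facts.

\begin{proposition}\label{known}
Consider finitely many labels.
\begin{itemize}
\item[(a)] {\rm(\cite{CH,HS})} The BPHZ models of $\xi_\vr$ converge in every $L^q(\PP)$ as $\vr\to0$. The moments of their norms on a unit box are bounded uniformly in $\vr$, and the bound depends on the kernels only through an upper bound for $\|K_j\|_{2-\kappa}$. The same holds if some labels are given the order $4-\kappa$ instead.
\item[(b)] {\rm(\cite{BCCH})} Let $U\in\CD^{\gamma,\eta}$ for the BPHZ model of $\xi_\vr$. Suppose that, below degree $\gamma$, the difference $U-\sum_j\CI_j\widehat\CN_{\Phi^j}(U)$ takes values in the polynomials. Then $u=\CR U$ satisfies, for every smooth $f$ and $t>0$,
\begin{align*}
\CR\widehat\CN_f(U)=\CN_f(u)+(\CC[g;\Phi]f)(u).
\end{align*}
\item[(c)] {\rm(\cite{BGHZ})} For the single kernel $K_0$, the difference between $\Fc_\vr(\Gamma,\bar\sigma)$ and the BPHZ counterterm of the equation with coefficients $(\Gamma,\bar\sigma)$ converges as $\vr\to0$. The convergence holds for the coefficient of each tree.
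\end{itemize}
\end{proposition}

Statement (b) is the pointwise algebraic identity behind the renormalised equation of \cite{BCCH}. It does not use that the kernels invert differential operators. Statement (c) is the convergence of renormalisation constants through which the main theorem of \cite{BGHZ} is proved.

\section{Asymptotics of the counterterms}\label{asym}

We write $g_{\vr,\ve,L}$ for the BPHZ constants of the kernels $(K_j^{\ve,L})_{j\ge0}$. The scale invariance of white noise gives
\begin{align}\label{scaling}
g_{\lambda\vr,\lambda\ve,\lambda L}(\tau)=\lambda^{k/2-2}g_{\vr,\ve,L}(\tau),\qquad\tau\in\CT_k.
\end{align}

\subsection{Change of kernels}

\begin{lemma}\label{compare}
Let $K_j,\tilde K_j$ be kernels with $\|K_j\|_{2-\kappa}+\|\tilde K_j\|_{4-\kappa}\le m_j$. Let $g$ and $\tilde g$ be the BPHZ constants for $K$ and for $K+\tilde K$. For $\tau\in\CT_2\cup\CT_4$, the difference $\tilde g(\tau)-g(\tau)$ converges as $\vr\to0$. Its limit is bounded by $C\prod_em_{j(e)}$, where $e$ runs over the labelled edges of $\tau$.
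\end{lemma}

\begin{proof}
Only the labels of $\tau$ matter, and by homogeneity we may take $m_j=1$. Enlarge the structure by edges $\tilde\CI_j,\tilde\CI_j'$, of degrees $4-\kappa$ and $3-\kappa$, representing $\tilde K_j$ and $\partial_x\tilde K_j$. Each new edge adds $2$ to \eqref{deg}. So no tree of negative degree contains one, and the BPHZ constants of the enlarged structure are again $g$.

Let $\widehat{\bm\Pi}$ be its stationary BPHZ lift. Let $\iota$ replace each $\CI_j$ by $\CI_j+\tilde\CI_j$, and each $\CI_j'$ by $\CI_j'+\tilde\CI_j'$. The subtrees extracted in the renormalisation contain no new edge. Therefore $\widehat{\bm\Pi}\iota$ is the canonical lift for $K+\tilde K$, renormalised by $g$.

For a tree $\tau'$ without polynomial decorations, put $\mathfrak m(\tau')=\E(\widehat{\bm\Pi}\iota\tau')(0)$. By stationarity we may replace evaluation at $0$ by integration against a fixed test function. The stationary lift is recovered from the recentred one through polynomials in the quantities $(D^lK*\Pi_0\tau'')(0)$, which are controlled by the model. By Proposition \ref{known}(a), the numbers $\mathfrak m(\tau')$ are therefore bounded by a constant, and they converge as $\vr\to0$.

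Contracting a subtree in $\CT_2$ creates a node without noise and without outgoing edges $\CI'$. Such a node belongs to no subtree in $\CT_2$. Hence, on $\CT_2\cup\CT_4$, successive renormalisations simply add their constants. With $h=\tilde g-g$, the BPHZ condition for $\tilde g$ becomes
\begin{align*}
0=\mathfrak m(\tau)+h(\tau)+\sum_{\tau_1}h(\tau_1)\mathfrak m(\tau/\tau_1)+\sum_{\{\tau_1,\tau_2\}}h(\tau_1)h(\tau_2)\mathfrak m(\tau/\tau_1\tau_2).
\end{align*}
The sums run over proper subtrees in $\CT_2$ and over disjoint pairs of them. They are empty for $\tau\in\CT_2$. This proves the claim first on $\CT_2$ and then on $\CT_4$.
\end{proof}

\subsection{Expansion in the stiffness parameter}

Let $I_\vr=\Fc_\vr(0,\sigma)$ be the counterterm that produces the It\^o solution. Define
\begin{align*}
\MD_{\vr,\ve}[\Phi]f=Df\,I_\vr-\CC[g_{\vr,\ve,1};\Phi]f .
\end{align*}

\begin{proposition}\label{expansion}
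Let $\Phi\in\CS$ satisfy $\Phi_{s=0}=\id$. Then the coefficients of $\MD_{\vr,\ve}[\Phi]$ converge in $C^\infty(N)$ as $\vr\to0$. The limit satisfies
\begin{align}\label{Dexp}
\MD_\ve[\Phi]=\ve^{-1}\MD^{(1)}[\Phi]+|\log\ve|\,\MD^{(2)}[\Phi]+\MD^{(3)}[\Phi]+O(\ve^\kappa),
\end{align}
uniformly on bounded sets of $\Phi$, where the $\MD^{(l)}$ are continuous polynomials on $\CS$. Moreover,
\begin{align}\label{onM}
\MD^{(1)}[\varphi]\vp=Y_1,\qquad\MD^{(2)}[\varphi]\vp=Y_2\qquad\text{on }M.
\end{align}
\end{proposition}

\begin{proof}
For a tree $\tau$, let $\bar\tau$ be the same tree with all labels equal to $0$. Put
\begin{align*}
g^\flat_{\vr,L}(\tau)=g_{\vr,1,L}(\bar\tau)\prod_ee_{j(e)}(0).
\end{align*}
These are the BPHZ constants of the kernels $e_j(0)K_0^{1,L}$. We split
\begin{align}\label{split}
\MD_{\vr,\ve}[\Phi]f=\big(Df\,I_\vr-\CC[g^\flat_{\vr,\ve};\Phi]f\big)-\CC[g_{\vr,\ve,1}-g^\flat_{\vr,\ve};\Phi]f .
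\end{align}

{\it Step 1. The first term.} Since $\sum_je_j(0)\Phi^j=\id$, multilinearity shows that $\CC[g^\flat_{\vr,1};\Phi]f$ does not depend on $\Phi$. It is the second component of the BPHZ counterterm of the system
\begin{align*}
(\partial_t-\Delta)u=\sigma_i(u)\xi_{i,\vr},\qquad(\partial_t-\Delta)y=\CN_f(u).
\end{align*}
This system is the image, under the diffeomorphism $(u,y)\mapsto(u,y+f(u))$, of the system with $\Gamma=0$ and noise fields $(\sigma_i,0)$. The counterterm \eqref{geo-ct} transforms as a vector field, so here it equals $(I_\vr,Df\,I_\vr)$. By Proposition \ref{known}(c), the two-noise and four-noise parts of $Df\,I_\vr-\CC[g^\flat_{\vr,1};\Phi]f$ converge, say to $\MD'f$ and $\MD''f$. The counterterm $I_\vr$ has no logarithmic part, because the curvature vanishes. By \eqref{scaling}, the first term of \eqref{split} therefore converges to $\ve^{-1}\MD'f+\MD''f$.

{\it Step 2. The second term.} Fix $\tau\in\CT_k$. For $L\ge1$, consider
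\begin{align*}
q(L)=\lim_{\vr\to0}\big(g_{\vr,1,L}-g^\flat_{\vr,1}\big)(\tau).
\end{align*}
By Lemmas \ref{kernels} and \ref{compare}, the limit $q(1)$ exists. By the same lemmas and \eqref{scaling}, so does
\begin{align}\label{increment}
q(L)-q(L')=L^{k/2-2}\lim_{\vr\to0}\big(g_{\vr,1/L,1}-g_{\vr,1/L,L'/L}\big)(\tau),\qquad 1\le L'\le L\le2L'.
\end{align}
Hence $q$ is well defined and locally bounded. Also, $(g_{\vr,\ve,1}-g^\flat_{\vr,\ve})(\tau)$ converges to $\ve^{k/2-2}q(1/\ve)$.

Suppose that $\tau$ has a nonzero label. Then \eqref{increment} is $O(L^{k/2-2-\kappa})$. Summing over dyadic scales, we find that $q(\infty)$ exists and that
\begin{align*}
\ve^{k/2-2}q(1/\ve)=\ve^{k/2-2}q(\infty)+O(\ve^\kappa).
\end{align*}

Suppose that all labels are zero. Then the kernels do not depend on $\ve$, and \eqref{scaling} gives
\begin{align*}
q(LL')=q(L)+L^{k/2-2}q(L').
\end{align*}
For $k=4$, local boundedness implies that $q$ is a multiple of $\log L$. For $k=2$, exchanging $L$ and $L'$ shows that $q$ is a multiple of $1-1/L$.

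All constants in this step grow at most polynomially in the labels, and for fixed $\ve$ they are uniform in $\vr$. Since $\Phi^j$ decreases rapidly, we may sum over trees. This proves \eqref{Dexp}.

{\it Step 3. The logarithmic term on $M$.} Only trees in $\CT_4$ with zero labels contribute to $\MD^{(2)}$. For $\Phi=\varphi$ and $f=\vp$, their sum in \eqref{C} is the four-noise part of the BPHZ counterterm for $(\Gamma,\bar\sigma)=(-D^2\vp,D\vp\,\sigma)$. By Proposition \ref{known}(c), this is $-|\log\vr|H$ plus a convergent term. By \eqref{scaling}, replacing $g_{\vr,\ve,1}$ by $g^\flat_{\vr,\ve}$ on these trees amounts to replacing $\vr$ by $\vr/\ve$. So they contribute $|\log\ve|H$ to the limit of the second term of \eqref{split}. As $M$ is totally geodesic, this field $H$ equals $Y_2$ on $M$.

{\it Step 4. The leading term on $M$.} Only $\CT_2$ contributes to $\MD^{(1)}$. Fix $p\in M$. At this point,
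\begin{align*}
\mathbf K:=\sum_jK_j^\ve D\varphi^j(p)=\big[\zeta e^{-tA/\ve^2}G\big].
\end{align*}
Let $y=\mathbf K\sigma_i(p)*\xi_{i,\vr}$. The trees in $\CT_2$ have the shapes $\Xi\,\CI\Xi$ and $\CI'\Xi\,\CI'\Xi$. Thus the two-noise part of $-\CC[g_{\vr,\ve,1};\varphi]\vp$ at $p$ is
\begin{align*}
D(D\vp\,\sigma_i)\,\E[\xi_{i,\vr}\,y]-D^2\vp\big[\E\,\partial_xy\otimes\partial_xy\big].
\end{align*}
We subtract the same expression with $K_0$ in place of $\mathbf K$. By Step 1, the subtracted expression and the two-noise part of $D\vp\,I_\vr$ together have a limit which does not depend on $\ve$.

Since $\mathbf K-K_0=O(|z|)$ near $0$, the difference of the first terms tends to zero with $\vr$. The difference of the second terms converges, because $\partial_x(\mathbf K-K_0)$ is bounded and $\partial_xK_0$ is integrable. Its limit is
\begin{align*}
D^2\vp\Big[\int_{\R^2}(\partial_xG)^2\big(1-e^{-t\ML/\ve^2}\big)Q\,\ud z\Big]+O(1),
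\end{align*}
where $O(1)$ accounts for the truncation. Finally, $\int_\R(\partial_xG)^2\ud x=(4t)^{-1}(8\pi t)^{-1/2}$. So the integral equals $\ML^{1/2}Q/(4\sqrt2\,\ve)$, which completes the proof of \eqref{onM}.
\end{proof}

\section{Rigorous limit of the corrected system}\label{rig}

The conclusion of Theorem \ref{thm1} confines $u^\ve$ to a fixed compact set. We may therefore assume that $X,B,Y_1,Y_2$ and the $\sigma_i$ have compact support. Then $u^\ve$ is global. It is the limit in probability, as $\vr\to0$, of the solutions of
\begin{align}\label{moll}
\partial_tu=\Delta u+\ve^{-2}X(u)+(B_\ve+I_\vr)(u)+\sigma_i(u)\xi_{i,\vr}.
\end{align}

\subsection{The Hilbert expansion}

Let $u$ solve \eqref{moll} with $u(0)\in C^\eta(\T;N)$, and let $\Phi\in\CS$ satisfy $\Phi_{s=0}=\id$. We differentiate
\begin{align*}
t'\mapsto e^{(t-t')\Delta}\Phi_{(t-t')/\ve^2}(u(t'))
\end{align*}
and integrate from $0$ to $t$. This is allowed because $|\partial_xu(t')|^2\le Ct'^{\,\eta-1}$. As long as $u$ stays in $N$, we obtain
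\begin{align}\label{duh}
u(t)=e^{t\Delta}\Phi_{t/\ve^2}(u(0))+\int_0^te^{(t-t')\Delta}\Big(\CN_{\Phi_s}(u)+\big(\CC[g_{\vr,\ve,1};\Phi]\Phi_s\big)(u)+h_s(u)\Big)(t')\,\ud t',
\end{align}
where $s=(t-t')/\ve^2$ and
\begin{align}\label{h}
h_s=\ve^{-2}\big(D\Phi_sX-\partial_s\Phi_s\big)+D\Phi_sB_\ve+\MD_{\vr,\ve}[\Phi]\Phi_s .
\end{align}
By Proposition \ref{known}(b), the first two terms in the integral form a BPHZ-renormalised nonlinearity. We want to choose $\Phi$ so that $h$ stays bounded. Insert
\begin{align}\label{ansatz}
\Phi=\varphi+\ve\chi^{(1)}+\ve^2|\log\ve|\,\chi^{(2)},\qquad\chi_0^{(1)}=\chi_0^{(2)}=0,
\end{align}
into \eqref{h}, let $\vr\to0$, and use \eqref{Dexp}.

$\bullet$ {\it Order $\ve^{-2}$}: the condition is $\partial_s\varphi_s=D\varphi_sX$, which holds for the flow.

$\bullet$ {\it Orders $\ve^{-1}$ and $|\log\ve|$}: the conditions are
\begin{align}\label{hier}
\partial_s\chi_s^{(l)}-D\chi_s^{(l)}X=\MD^{(l)}[\varphi]\varphi_s-D\varphi_sY_l,\qquad l=1,2.
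\end{align}

$\bullet$ {\it Order one}: what remains is
\begin{align*}
h_s^*=D\varphi_sB-D\chi_s^{(1)}Y_1+\MD^{(3)}[\varphi]\varphi_s+\frac{\ud}{\ud\lambda}\Big|_{\lambda=0}\MD^{(1)}[\varphi+\lambda\chi^{(1)}]\big(\varphi_s+\lambda\chi_s^{(1)}\big).
\end{align*}

\subsection{Existence of the expansion}

\begin{proposition}\label{hilbert}
There are sequences $\Phi^\ve=(\Phi^{\ve,j})_{0\le j\le J}$, with $J=\lceil1/\ve\rceil$, such that $\Phi^\ve_{s=0}=\id$ and $\Phi^\ve=\varphi+O(\ve)$ in $\CS$. In any fixed seminorm of $\CF$, the corresponding family \eqref{h} satisfies $h^\ve=h^*+O(\ve^\kappa)$, provided that $\vr$ is small enough in terms of $\ve$.
\end{proposition}

\begin{proof}
The right-hand side of \eqref{hier} belongs to $\CF$. On $M$, its limit as $s\to\infty$ is $\MD^{(l)}[\varphi]\vp-PY_l$. This vanishes by \eqref{onM}, since $Y_l$ is tangent. So Lemma \ref{corrector} gives $\chi^{(1)},\chi^{(2)}\in\CF$.

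In the sequence \eqref{ansatz}, discard the terms with $j>J$, and add $e_1(0)^{-1}\sum_{j>J}e_j(0)\Phi^j$ to $\Phi^1$. This preserves the value at $s=0$ and changes the sequence by $O(\ve^l)$ for every $l$. By Proposition \ref{expansion}, the terms of \eqref{h} not listed above are $O(\ve^\kappa+\ve|\log\ve|)$ in the limit $\vr\to0$.
\end{proof}

We can now define the drift of the limit equation. By Proposition \ref{known}(c), the counterterm $\Fc_\vr(-D^2\vp,D\vp\,\sigma)$ minus the corresponding BPHZ counterterm converges to a smooth field $\Fc_*$. We set
\begin{align}\label{V}
V=h_\infty^*-D\vp\,B-\Fc_* .
\end{align}
This field does not depend on $B$, $\eta$ or $\kappa$. Its tangency to $M$ is proved in Lemma \ref{tangent}. From now on $\vr=\vr(\ve)$ is so small that, in the finitely many norms that we use, each of the above limits $\vr\to0$ is attained up to an error $\ve$.

\subsection{Fixed point problem and uniform estimates}

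Put $\omega_0=1$ and $\omega_j=\ve^\kappa j^{n_0+2}$ for $j\ge1$. Let $Z^\ve$ be the BPHZ model of $\xi_\vr$ for the kernels $K_j^\ve/\omega_j$, $0\le j\le J$, restricted to degrees below $2$. We give the model space the $\ell^1$ norm in the basis of trees. The product and the maps $\CI_j$ then have norm at most one. The estimates of \cite{Hai14} hold for Banach model spaces and do not involve their dimension. Their constants are therefore independent of $J$.

\begin{lemma}\label{model}
All moments of the norm of $Z^\ve$ on a unit box are bounded uniformly in $\ve$.
\end{lemma}

\begin{proof}
The model norm is a supremum over trees, and the trees have a bounded number of edges. The re-expansion of a tree has a bounded number of terms. Its coefficients are products of powers of $z-z'$ and of the polynomial coefficients in the re-expansions of planted trees $\CI_j\tau$. So it suffices to control the supremum of the seminorms of these coefficients and of the distributions $\Pi_z\tau$.

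Each such quantity is homogeneous of degree one in the kernel of each edge. By Lemma \ref{kernels}, $\|K_j^\ve/\omega_j\|_{2-\kappa}\le C(1+j)^{-2}$. Apply Proposition \ref{known}(a) to the boundedly many labels of a single tree. It bounds the $L^q(\PP)$ norm of the seminorm by $C_q\prod_e(1+j(e))^{-2}$. This is summable over all trees.
\end{proof}

Let $\CG_j$ be the abstract convolution with $G_j^\ve/\omega_j$, composed with restriction to positive times. We identify functions of class $C^\gamma$ on $\{t>0\}$ with their Taylor lifts. Set
\begin{align*}
v^\ve(t)=e^{t\Delta}\Phi^\ve_{t/\ve^2}(u(0)),\qquad
\CB^\ve(u)(t)=\int_0^te^{(t-t')\Delta}h^\ve_{(t-t')/\ve^2}(u(t'))\,\ud t' .
\end{align*}
We compare two equations over the same model $Z^\ve$:
\begin{align}
U&=v^\ve+\CB^\ve(\CR U)+\sum_{j=0}^J\omega_j\CG_j\widehat\CN_{\Phi^{\ve,j}}(U),\label{U}\\
W&=e^{t\Delta}w(0)+\CG_0\big(\bar h(W)+\widehat\CN_\vp(W)\big).\label{W}
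\end{align}
Here $\bar h$ is any smooth field within distance $\ve$ of $h_\infty^*$ in $C^r$. By \eqref{V} and Proposition \ref{known}(b), one such choice makes $\CR W$ the solution of \eqref{gshe-moll} with
\begin{align}\label{data}
\Gamma=-D^2\vp,\qquad\bar\sigma_i=D\vp\,\sigma_i,\qquad b=D\vp\,B+V.
\end{align}

\begin{proposition}\label{step}
For every $\Lambda\ge1$ there are $T_0,\delta_0,C>0$, independent of $\ve$, with the following property. Suppose that the norm of $Z^\ve$ on $[-1,2]\times\T$ is at most $\Lambda$. Suppose that $w(0)$ is $M$-valued, that $\|w(0)\|_{C^\eta}\le\Lambda$, and that
\begin{align*}
\mathfrak e:=\ve^\kappa+\|u(0)-w(0)\|_{C^\eta}+\ve^{-\eta}\|\dist(u(0),M)\|_{L^\infty}\le\delta_0 .
\end{align*}
Then \eqref{W} has a solution on $[0,T_0]$, and $w=\CR W$ and the solution $u$ of \eqref{moll} satisfy
\begin{align*}
\sup_{t\le T_0}\|u(t)-w(t)\|_{L^\infty}+\|u(T_0)-w(T_0)\|_{C^\eta}\le C\mathfrak e,\qquad
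\|\dist(u(T_0),M)\|_{L^\infty}\le C\ve^{1/4}.
\end{align*}
\end{proposition}

\begin{proof}
{\it Step 1. The initial term.} The norm of a function $v$ in $\CD^{\gamma,\eta}$ is controlled by the supremum of
\begin{align*}
|v|+t^{(1-\eta)/2}|\partial_xv|+t^{1-\eta/2}\big(|\partial_tv|+|\Delta v|\big).
\end{align*}
For $j\ge1$, the norm of $e_j(t/\ve^2)e^{t\Delta}f$ is therefore at most a polynomial in $j$ times $\|f\|_{C^\eta}+\ve^{-\eta}\|f\|_{L^\infty}$. Take $f=\Phi^{\ve,j}(u(0))$. Since $\varphi^j$ vanishes on $M$ and $\Phi^\ve=\varphi+O(\ve)$, the last quantity is $O(j^{-l}\mathfrak e)$ for every $l$. For $j=0$ we use $\vp(w(0))=w(0)$. Summing over $j$ gives
\begin{align*}
\|v^\ve-e^{t\Delta}w(0)\|_{\gamma,\eta}\le C\mathfrak e .
\end{align*}

{\it Step 2. The contraction.} We work in the sector spanned by the polynomials and the trees $\CI_j\tau$. Its lowest nonzero degree is $\frac12-2\kappa$. By the rules for products, composition and differentiation \cite[Section 6]{Hai14}, the map $\widehat\CN_f$ sends $\CD^{\gamma,\eta}$ to $\CD^{\bar\gamma,2\eta-2}$, where $\bar\gamma=\frac1{10}-2\kappa>0$. The lowest degree in its range is $-\frac32-\kappa$. On bounded sets it is bounded and Lipschitz, with constants $C\|f\|_{C^r}$. We have
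\begin{align*}
2\eta-2>-2,\qquad\bar\gamma+2-\kappa>\gamma,\qquad(2\eta-2)+2-\kappa>\eta.
\end{align*}
By \cite[Theorem 7.1 and Lemma 7.3]{Hai14} and Lemma \ref{kernels}, the operators $\CG_j$ map this space back to $\CD^{\gamma,\eta}$ on $[0,T_0]$. Their norms are at most $CT_0^{\kappa'}$ for some $\kappa'>0$, uniformly in $j$ and $\ve$. Hence, for small $T_0$, the right-hand side of \eqref{W} is a $\frac14$-contraction on the unit ball centred at $e^{t\Delta}w(0)$, and it maps this ball into the concentric ball of radius $\frac12$.

The terms with $j\ge1$ in \eqref{U} have total size and Lipschitz constant at most
\begin{align*}
C\sum_{j\ge1}\omega_j\|\Phi^{\ve,j}\|_{C^r}\le C\ve^\kappa.
\end{align*}
Next, $\CB^\ve(u)=\sum_{j\ge0}G_j^\ve*\mathbf 1_{t>0}h^{\ve,j}(u)$. By Lemma \ref{kernels} and the classical Schauder estimate, convolution with $G_j^\ve$ maps $L^\infty$ to $C^\gamma$ with norm at most $C\ve^\kappa j^{n_0}$ for $j\ge1$. So the terms with $j\ge1$ again contribute $O(\ve^\kappa)$. Finally, $\Phi^{\ve,0}=\vp+O(\ve)$ and $h^{\ve,0}=\bar h+O(\ve^\kappa)$. For small $\delta_0$, equation \eqref{U} therefore has a solution in the same ball, and
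\begin{align*}
\|U-W\|_{\gamma,\eta}\le C\mathfrak e .
\end{align*}
This norm controls the supremum of the reconstruction on $[0,T_0]\times\T$, and its $C^{1/4}$ norm on $[T_0/2,T_0]\times\T$.

{\it Step 3. Identification of $\CR U$.} Decreasing $T_0$ and $\delta_0$, we may assume that $\CR U$ stays in a compact subset of the interior of $N$. By Proposition \ref{known}(b), it satisfies \eqref{duh} with $\Phi=\Phi^\ve$. So does $u$, as long as it stays in $N$. The noise is smooth, and both functions have finite norm $\sup(|v|+t^{(1-\eta)/2}|\partial_xv|)$. In this norm the difference of the two integrands is bounded by $Ct'^{\,\eta-1}$ times the norm of the difference on $[0,t']$. The singular Gronwall lemma gives $u=\CR U$ on $[0,T_0]$. This proves the first estimate.

{\it Step 4. Distance to $M$.} By Proposition \ref{known}(b) with $f=\id$, equation \eqref{moll} reads
\begin{align*}
\ve^{-2}X(u)=(\partial_t-\Delta)u-B_\ve(u)-\big(\MD_{\vr,\ve}[\Phi^\ve]\id\big)(u)-\CR\big(\sigma_i(U)\Xi_i\big).
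\end{align*}
Test this against a function of integral one and scale $\ve$, supported in the past of a point $z=(T_0,x)$. Since $u$ is bounded in $C^{1/4}$ there, the left-hand side gives $\ve^{-2}(X(u(z))+O(\ve^{1/4}))$. The four terms on the right give $O(\ve^{-7/4})$, $O(\ve^{-1})$, $O(\ve^{-1})$ and $O(\ve^{-3/2-\kappa})$, the last one by the reconstruction theorem. Hence $|X(u(z))|\le C\ve^{1/4}$, and we conclude by Lemma \ref{flow}.
\end{proof}

We record some uniformity properties of this proof. Let $0<\theta\le1$, and replace $(\sigma,Y_1,Y_2)$ by $(\theta^{1/2}\sigma,\theta Y_1,\theta^2Y_2)$. The contribution of $\CT_k$ is multiplied by $\theta^{k/2}$, and $\chi^{(l)}$ is multiplied by $\theta^l$. So $V$, $\Fc_*$ and $h_\infty^*-D\vp\,B$ become polynomials in $\theta$ without constant term. The constants of Proposition \ref{step} are uniform in $\theta$ and for $B$ in bounded sets. They are also unchanged on longer circles, since all norms are suprema of local quantities.

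The next proof isolates a counterterm by sending the noise to zero, an idea taken from \cite{BGHZ}.

\begin{lemma}\label{tangent}
The field $V$ is tangent to $M$.
\end{lemma}

\begin{proof}
Take $B=0$, and let $V_\theta$ correspond to $\theta^{1/2}\sigma$. Put $V_\theta^\perp=((1-P)V_\theta)\circ\vp$. Suppose that this polynomial in $\theta$ is not zero. Let $\theta^kV^\perp_{(k)}$, with $k\ge1$, be its lowest term, and choose $p\in M$ with $V^\perp_{(k)}(p)\ne0$.

Let $Z$ be the limiting BPHZ model for the kernel $K_0$. Let $W_\theta$ solve \eqref{W} for this model, with $w(0)=p$ and $\bar h=h_\infty^*$. Let $\widetilde W_\theta$ solve the same equation with $\bar h=h_\infty^*-V_\theta^\perp$. Then $\tilde w_\theta=\CR\widetilde W_\theta$ is the solution of \eqref{gshe} with a tangent drift, so it is $M$-valued.

Fix $\Lambda$ so large that the model bound in Proposition \ref{step} has probability at least $\frac12$. Apply that proposition with $u(0)=w(0)=p$, and let $\ve\to0$. For each $\theta$ we find that, with positive probability, $Z$ has norm at most $\Lambda$ and $w_\theta(T_0)=\CR W_\theta(T_0)$ is $M$-valued. Fix one such realisation for each $\theta$.

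As $\theta\to0$, both $W_\theta$ and $\widetilde W_\theta$ tend to the constant $p$ in $\CD^{\gamma,\eta}$. The gradient term in \eqref{W} is quadratic in $\partial_xW$, and all the other coefficients tend to zero. So the Lipschitz constant of the right-hand side between these two solutions is $o(1)$. Subtracting the equations gives
\begin{align*}
\theta^{-k}(w_\theta-\tilde w_\theta)(T_0,0)\to T_0V_{(k)}^\perp(p).
\end{align*}
The left-hand side is a multiple of the difference of two points of $M$ which tend to $p$. Its limit therefore lies in $T_pM$. This is a contradiction, since $V_{(k)}^\perp(p)$ is a nonzero element of $\ker P$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{proof1}

We may assume $\alpha<\frac12$.

{\it Step 1. The initial layer.} Since the $\sigma_i$ are bounded, the stochastic convolution in the mild form of \eqref{main} has $C^\alpha$ norm $O_\PP(1)$ on $[0,1]\times\T$. This follows from the Burkholder inequality and Kolmogorov's criterion. Put $s=t/\ve^2$. The drift has Lipschitz constant $O(\ve^{-2})$, so Gronwall's lemma bounds the $C^\alpha$ seminorm of $u^\ve(t)$ by $O_\PP(1)e^{Cs}$. Now use $\|e^{t\Delta}f-f\|_{L^\infty}\le Ct^{\alpha/2}\|f\|_{C^\alpha}$ in the mild form. We get
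\begin{align*}
u^\ve(t)=u_0+\ve^{-2}\int_0^tX(u^\ve(t'))\,\ud t'+O_\PP(\ve^\alpha)e^{Cs}.
\end{align*}
A second application of Gronwall's lemma gives a constant $C_1$ such that, uniformly in $t\le1$,
\begin{align}\label{layer}
\|u^\ve(t)-\varphi_s(u_0)\|_{L^\infty}+\ve^\alpha\|u^\ve(t)\|_{C^\alpha}=O_\PP(\ve^\alpha)e^{C_1s}.
\end{align}

Set $c_0=\alpha/(2C_1)$ and $t_\ve=c_0\ve^2|\log\ve|$. With $c$ as in Lemma \ref{flow}, choose $\eta=\frac14\min(\alpha/2,cc_0)$. Then $u^\ve(t_\ve)-\vp(u_0)$ is $O_\PP(\ve^{4\eta})$ in $L^\infty$ and $O_\PP(\ve^{-\alpha/2})$ in $C^\alpha$. Since $\eta\le\alpha/8$, interpolation yields
\begin{align}\label{prepared}
\|u^\ve(t_\ve)-\vp(u_0)\|_{C^\eta}+\ve^{-\eta}\|\dist(u^\ve(t_\ve),M)\|_{L^\infty}=O_\PP(\ve^{3\eta}).
\end{align}
The process $w$ is of class $C^{\alpha/2}$ in space-time up to $t=0$. Hence $\|w(t)-\vp(u_0)\|_{C^\eta}=O_\PP(\ve^{2\eta})$ for $t\le t_\ve$. Together with \eqref{layer}, this proves the theorem on $[0,t_\ve]$. For $t\ge t_\ve$, the term $\varphi_{t/\ve^2}(u_0)-\vp(u_0)$ is $O(\ve^{4\eta})$.

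{\it Step 2. Mollification.} Let $u_\vr$ solve \eqref{moll} with initial value $u_0$. Let $w_\vr$ solve \eqref{gshe-moll} with the coefficients \eqref{data} and initial value $\vp(u_0)$. By Lemma \ref{tangent}, $w_\vr$ is $M$-valued and converges to the solution of \eqref{limit}. We decrease $\vr(\ve)$ so that $u_\vr-u^\ve$ and $w_\vr-w$ are at most $\ve$ in $C([0,T];C^\eta)$ on $\{T<T_*\}$, outside an event of probability $\ve$.

{\it Step 3. Iteration.} Consider the event on which $T<T_*$, the norm of $Z^\ve$ on $[-1,T+2]\times\T$ is at most $\Lambda$, and $\sup_{t\le T}\|w_\vr(t)\|_{C^\eta}\le\Lambda$. By Lemma \ref{model} and Step 2, its complement in $\{T<T_*\}$ has small probability if $\Lambda$ is large, uniformly for small $\ve$.

Let $\mathfrak e_k$ be the quantity $\mathfrak e$ of Proposition \ref{step}, evaluated for $(u_\vr,w_\vr)$ at time $t_\ve+kT_0$. By Step 1, we have $\mathfrak e_0\le2\ve^\kappa$ with probability tending to one. Both equations are local in time, so we may apply the proposition afresh at each of these times that does not exceed $T$. It gives
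\begin{align*}
\mathfrak e_{k+1}\le\ve^\kappa+C\mathfrak e_k+C\ve^{1/4-\eta}\le C'\mathfrak e_k .
\end{align*}
The number of steps is at most $1+T/T_0$, which does not depend on $\ve$. Hence $|u_\vr-w_\vr|\le C(\Lambda,T)\ve^\kappa$ on $[t_\ve,T]\times\T$. We let $\ve\to0$ and then $\Lambda\to\infty$. This proves the theorem with $\delta=\kappa/2$. \qed

\section{The uncorrected system and Langevin dynamics}\label{further}

\subsection{Proof of Theorem \ref{thm2}}

If $k=2$, we extend $Y_1$ by zero. Put $\theta=\mu^{1/2}$ and $\ve'=\ve/\theta$. The function $u(\mu t,\theta x)$ lives on a circle of length $1/\theta$. It solves \eqref{raw} with $\ve'$, $\mu B$ and $\theta^{1/2}\sigma$ in place of $\ve$, $B$ and $\sigma$, and with new white noises. We may view this as the corrected system for $\theta^{1/2}\sigma$, with $B$ replaced by
\begin{align*}
B'=\mu B+\frac\theta{\ve'}Y_1+\theta^2|\log\ve'|\,Y_2 .
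\end{align*}
In both cases $\ve'\to0$, $\theta\to0$ and $B'\to Y_k$.

We write $\theta^{1/2}\sigma_i\xi_i=(\theta^{1/4}\sigma_i)(\theta^{1/4}\xi_i)$, and use the BPHZ model of $\theta^{1/4}\xi_\vr$. This does not change the counterterms. Each random seminorm in the proof of Lemma \ref{model} gains a factor $\theta^{1/4}$ or smaller. Taking the supremum over $O(1/\theta)$ unit boxes costs a factor $\theta^{-1/q}$ in $L^q(\PP)$. With $q\ge4$, we see that the model norm on the whole circle is $O_\PP(1)$ on bounded time intervals. So Proposition \ref{step} applies with uniform constants.

Step 1 of Subsection \ref{proof1} applies equally to \eqref{raw}. The rescaling does not increase H\"older norms, and $\ve'\ge\ve$. By \eqref{prepared}, at the rescaled time $t_\ve/\mu\to0$ we have $\mathfrak e\to0$ in probability, for the $M$-valued datum $w(0,x)=\vp(u_0(\theta x))$. The $C^\eta$ seminorm of this datum tends to zero.

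In \eqref{W}, the noise coefficients now tend to zero, and $\bar h$ tends to $D\vp\,Y_k$. Denote the flow of the latter field again by $\psi_t$, and put $\bar w(t)=\psi_t(e^{t\Delta}w(0))$. Then
\begin{align*}
(\partial_t-\Delta)\bar w=(D\vp\,Y_k)(\bar w)-D^2\psi_t\big[\partial_xe^{t\Delta}w(0),\partial_xe^{t\Delta}w(0)\big].
\end{align*}
The last term and $\widehat\CN_\vp(\bar w)$ tend to zero in $\CD^{\bar\gamma,2\eta-2}$. So the Taylor lift of $\bar w$ solves \eqref{W} up to $o(1)$, and the contraction property gives $W-\bar w\to0$. Also $\bar w(t)-\psi_t(w(0))\to0$ in $C^\eta$, uniformly for $t\le T_0$.

By Proposition \ref{step}, the claim follows on a time interval of length $T_0$. At its end we again have $\mathfrak e\to0$, now for the datum $\psi_{T_0}(w(0))$. This datum is $M$-valued, and its $C^\eta$ seminorm tends to zero. Finitely many repetitions complete the proof. \qed

\subsection{Proof of Corollary \ref{cor}}

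Here $A=D^2F$ is symmetric. So $P$ is orthogonal, and \eqref{conn} is the Levi-Civita connection.

Fix $p\in M$. The expressions \eqref{Y} do not depend on the orthonormal basis $(\mathbf e_i)$. We choose it so that $A(p)\mathbf e_i=a_i\mathbf e_i$. If $a_i>0$, then $P\mathbf e_i=0$ at $p$. If $a_i=0$, then $\nabla(P\mathbf e_i)=0$ at $p$, because $P(DP)P=0$. Hence every term of \eqref{H} vanishes, and $Y_2=0$.

Next, $\ML^{1/2}Q=2\theta\sum_i\sqrt{2a_i}\,\mathbf e_i\otimes\mathbf e_i$. Differentiating $D\vp\operatorname{grad}F=0$ twice in the direction $\mathbf e_i$ gives, without summation,
\begin{align*}
2a_iD^2\vp[\mathbf e_i,\mathbf e_i]=-P\operatorname{grad}\partial_i^2F\quad\text{at }p.
\end{align*}
Therefore
\begin{align*}
Y_1=-\frac\theta2\sum_{a_i>0}\frac{P\operatorname{grad}\partial_i^2F}{2\sqrt{a_i}}=-\frac\theta2\operatorname{grad}_M\tr A^{1/2}.
\end{align*}
The last equality is the formula for the derivative of $\tr f(A)$ along $M$. Here $f$ is smooth, vanishes near $0$, and equals the square root near the positive spectrum.

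Under the symmetry hypothesis, $Y_1$ is an invariant tangent field. So it vanishes, and we extend $Y_1$ and $Y_2$ by zero. The BPHZ constants and \eqref{geo-ct} are unchanged by orthogonal transformations of the noise. Hence every term of \eqref{V} is equivariant along $M$. By Lemma \ref{tangent}, $V$ is an invariant tangent field, so $V=0$. \qed

\appendix

\section{Two examples on the sphere}\label{appEx}

Let $M=S^2\subset\R^3$. Take first $F=\frac18a(u)(|u|^2-1)^2$ with $a>0$, and the additive noise of Corollary \ref{cor}. The nonzero eigenvalue of $D^2F$ on $M$ is $a$. So $Y_1=-\frac\theta2\operatorname{grad}_M\sqrt a$. Although $F$ vanishes on the whole sphere, the solution of \eqref{raw} descends the function $\sqrt a$ on the time scale $\ve$.

Take next $X=(1-|u|^2)u$ and $\sigma_i=f(u)\mathbf e_i$. Then $\vp(u)=u/|u|$, and $\ML^{1/2}Q$ is a multiple of $p\otimes p$ at $p\in M$. Hence $Y_1=0$. For tangent vectors of an adapted orthonormal basis, $\nabla_{P\sigma_k}P\sigma_i=f\,\partial_kf\,\mathbf e_i$ at $p$. Inserting this into \eqref{H} gives
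\begin{align*}
Y_2=-\frac1{8\sqrt3\,\pi}\operatorname{grad}_Mf^4 .
\end{align*}
So the solution moves towards regions of weaker noise, on the time scale $|\log\ve|^{-1}$.

\section{The sign of the logarithmic term}\label{appH}

The form of \eqref{geo-ct} is quoted from \cite{BGHZ}. Since curvature conventions vary, we record the calculation that matches its sign and constant with ours.

Work at a point where $\Gamma=0$, and keep the terms that are linear in both $D\Gamma$ and $D\bar\sigma$. Write $(a;b,c)=(D_a\Gamma)[b,c]$, so that $R(a,b)c=(a;b,c)-(b;a,c)$. Put $s_{ik}=\nabla_{\bar\sigma_i}\bar\sigma_k$. Let $C(z)$ be the covariance of the linear solution, normalised by $C(0)=0$. For $t>0$ it satisfies $\partial_tC=\Delta C=-\frac12G$.

Integrate over $\{\vr^2<t<1\}$, and set $\ell=\int G^3=|\log\vr|/(2\sqrt3\,\pi)$. Integration by parts gives, up to bounded terms,
\begin{align*}
\int G\,\partial_xG\,\partial_xC=\frac\ell4,\qquad\int(\partial_xG)^2C=-\frac\ell2 .
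\end{align*}
The trees that contribute are $(\CI'\Xi)^2\,\CI(\Xi\CI\Xi)$ and $\CI'(\Xi\CI\Xi)\,\CI'\Xi\,\CI\Xi$. After subtraction of the two-noise divergences, their contribution to the mean of the nonlinearity is
\begin{align*}
\frac\ell2\Big((s_{ik};\bar\sigma_i,\bar\sigma_k)+(\bar\sigma_k;s_{ik},\bar\sigma_i)-2(\bar\sigma_i;s_{ik},\bar\sigma_k)\Big)
=\frac\ell2R(\bar\sigma_i,s_{ki}-2s_{ik})\bar\sigma_k=|\log\vr|\,H .
\end{align*}
The counterterm has the opposite sign, as in \eqref{geo-ct}.

\end{document}
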